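\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{THM}{Theorem}
\newtheorem{Question}{Question}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{define}[lem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathcal P}
\newcommand{\NN}{\mathcal N}
\newcommand{\e}{\epsilon}
\newcommand{\bi}{\mathbf i}
\numberwithin{equation}{section}

\title{Whitney's Extension Problem for H\"ormander Vector Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X_1,\dots,X_q$ be smooth vector fields satisfying H\"ormander's condition, and let $C^m_X$ be the space of functions with $m$ continuous derivatives along them. For every $m\ge1$ and every compact set $E$, we construct a linear extension operator $C^m_X(E)\to C^m_X$ whose norm is bounded locally uniformly in $E$. We characterize $C^m_X(E)$ by a bounded number of Glaeser refinements, each of which tests a bounded number of points at a time. For finite sets we prove a finiteness principle and construct linear approximate extension operators. The results apply to all Carnot groups, where the characterization was known for $m=1$. The Euclidean proofs normalize jets by a device that requires commuting derivatives. We replace it by a differential operator whose coefficients solve the homogeneous problem.
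\end{abstract}

\section{Introduction}

Let $X=(X_1,\dots,X_q)$ be smooth real vector fields on an open set $\Omega\subset\R^n$. We assume H\"ormander's condition: the fields and their iterated commutators span $\R^n$ at each point. For a word $\bi=(i_1,\dots,i_l)$, put $X_\bi=X_{i_1}\cdots X_{i_l}$ and $|\bi|=l$. The space $C^m_X(\Omega)$ consists of the functions $F$ for which $X_\bi F$ exists and is bounded and continuous whenever $|\bi|\le m$. Its norm is
\[
\|F\|=\max_{|\bi|\le m}\sup_\Omega|X_\bi F|.
\]
Derivatives are taken along the flows of the $X_j$. For continuous functions with continuous derivatives, this agrees with differentiation in the sense of distributions.

Fix $m\ge1$ and a compact set $\Omega_0\subset\Omega$. For compact $E\subset\Omega_0$, let $C^m_X(E)$ be the space of restrictions to $E$, with the quotient norm. Whitney's problems for this space are the following.

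\begin{Question}
Is there a bounded linear map $T:C^m_X(E)\to C^m_X(\Omega)$ with $Tf|_E=f$?
\end{Question}
\begin{Question}
How can we tell whether $f:E\to\R$ belongs to $C^m_X(E)$, and how large is its norm?
\end{Question}

In the first three theorems, $C$, $k$ and $L$ depend only on $X$, $\Omega_0$ and $m$.

\begin{THM}\label{t1}
For every compact $E\subset\Omega_0$ there is a linear map $T:C^m_X(E)\to C^m_X(\Omega)$ with $Tf|_E=f$ and $\|Tf\|\le C\|f\|_{C^m_X(E)}$.
\end{THM}

The \emph{jet} of $F$ at $x$ is $J_xF=(X_\bi F(x))_{|\bi|\le m}$. A \emph{bundle} over $E$ is a family $H=(H_x)_{x\in E}$, where $H_x$ is a set of jets at $x$. A function $F\in C^m_X(\Omega)$ is a \emph{section of $H$ on $S$} if $J_xF\in H_x$ for all $x\in S$.

Given $k$, we define the \emph{Glaeser refinement} $H'$. A jet $P\in H_x$ belongs to $H'_x$ if $P=J_xG$ for some $G\in C^m_X(\Omega)$ with this property:
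\begin{equation}\label{gl}
\parbox{0.84\textwidth}{for each $\e>0$ there is a neighborhood $V$ of $x$ such that, on every $S\subset E\cap V$ with $|S|\le k$, the bundle $H$ has a section $F$ with $\|F-G\|<\e$.}
\end{equation}
A section of $H$ on $E$ is also a section of $H'$. We put
\[
\|H\|_{[k]}=\sup_{S\subset E,\ |S|\le k}\ \inf\{\|F\|:F\text{ is a section of $H$ on }S\}.
\]
For $f:E\to\R$, let $H^0(f)$ be the bundle of all jets with value $f(x)$, and let $H^{l+1}(f)=H^l(f)'$.

\begin{THM}\label{t2}
There are $k$ and $L$ such that, for every compact $E\subset\Omega_0$, a function $f:E\to\R$ belongs to $C^m_X(E)$ if and only if no fiber of $H^L(f)$ is empty. In that case
\[
\|H^L(f)\|_{[k]}\le\|f\|_{C^m_X(E)}\le C\|H^L(f)\|_{[k]}.
\]
\end{THM}

Both theorems rest on a result about approximate extension. It treats the supremum-norm form of the problem studied by Drake \cite{D}, in which a weight records how closely each datum must be matched. We use the convention $\infty\cdot0=0$.

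\begin{THM}\label{t3}
Let $E\subset\Omega_0$ be finite and let $\mu:E\to[0,\infty]$. There is a linear map $T:\R^E\to C^m_X(\Omega)$ such that
\[
\|Tf\|+\max_E\mu\,|Tf-f|\le C\max_{S\subset E,\ |S|\le k}\ \inf_F\Big\{\|F\|+\max_S\mu\,|F-f|\Big\}.
\]
\end{THM}

The system $X$ is \emph{equiregular} if, for each $l$, the span of the commutators of length at most $l$ has constant dimension. Carnot groups are examples. For such systems, \eqref{gl} reduces to explicit inequalities among $k$ jets (Lemma \ref{whit}). We can also allow $\R^N$-valued functions and constraints on derivatives. A \emph{submodule} is a linear space of jets at a point that is closed under multiplication by jets of smooth scalar functions.

\begin{THM}\label{t4}
Let $X$ be equiregular. There are $k_*$ and $C$, depending only on $X,\Omega_0,m,N$, with the following property. Let $k\ge k_*$, let $E\subset\Omega_0$ be compact, and let $I$ be a bundle of submodules with $I'=I$. On the vector space of bundles $H=(f_x+I_x)_{x\in E}$ with $H'=H$, there is a linear map $T$ such that $TH$ is a section of $H$ on $E$ and $\|TH\|\le C\|H\|_{[k]}$.
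\end{THM}

On a Carnot group, left translations and a partition of unity extend Theorem \ref{t1} to all closed sets, with one constant. We do not treat the Sobolev versions of these problems.

\subsection{Background}

Whitney \cite{W1,W2} extended compatible families of jets on $\R^n$ and answered both questions on the line. Glaeser \cite{G} introduced refinements to treat $C^1(\R^n)$. After work of Brudnyi and Shvartsman \cite{BS} and of Bierstone, Milman and Paw\l ucki \cite{BMP}, Fefferman proved the Euclidean cases of Theorem \ref{t3} \cite{F1,F2}, Theorem \ref{t2} \cite{F3} and Theorem \ref{t1} \cite{F4}. Fefferman and Luli \cite{FL} treated vector-valued bundles. Linear operators for Euclidean Sobolev spaces were constructed by Fefferman, Israel and Luli \cite{FIL} and by Drake \cite{D}.

For noncommuting fields, the extension of \emph{prescribed} jets was studied by Franchi, Serapioni and Serra Cassano \cite{FSS}, by Vodop'yanov and Pupyshev \cite{VP}, and by Di Marco \cite{DM}. Drake, Israel and Zimmerman \cite{DIZ} recently characterized the traces of functions for $m=1$ on Carnot groups. We know of no earlier answer to either question for general $m$, even on the Heisenberg group.

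\subsection{Overview of the Proof of Theorem 1}

By the Rothschild--Stein lifting theorem we may assume equiregularity. We then begin with finite sets. The induction on labels, the Calder\'on--Zygmund decomposition and the use of Helly's theorem are adapted from Fefferman \cite{F1,F2}.

The central task is to attach compatible jets to the balls of the decomposition, although the data leave some derivatives undetermined. In $\R^n$ one sets these derivatives equal to those of a fixed polynomial; this is the coherency condition of \cite{FIL,D}. It works because the undetermined multi-indices form a monotonic set, so that the condition is translation invariant. In the Heisenberg group, let $E$ lie along the center. Then $X_1F$ and $X_2F$ are undetermined. But requiring $X_1P\equiv X_2P\equiv0$ forces $[X_1,X_2]P\equiv0$, and this derivative is prescribed by the data.

Our substitute is in Section \ref{s5}. From solutions of the homogeneous problem we build a differential operator that removes the undetermined part of a jet, one order at a time. The same operator produces the homogeneous solutions that it needs, and an induction on scales breaks the circle.

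Section \ref{s7} passes to compact sets. As in \cite{F3,F4}, we stratify by the dimensions of the fibers. On the lowest stratum we impose one more linear constraint, which lowers that dimension. Section \ref{s8} deduces the main theorems. No Euclidean extension theorem is used.

\section{Notation and Further Theory}

\subsection{Notation}

Until Section \ref{s8}, $X$ is equiregular and functions take values in $\R^N$, unless they are used as multipliers. We write $A\lesssim B$ if $A\le CB$ with $C$ depending only on $X,\Omega_0,m,N$. Such constants are called universal.

By a fixed partition of unity, Theorem \ref{t4} is local. So we may assume that $\Omega$ is bounded, that all coefficients below are smooth on its closure, and that there is a frame $Y_1,\dots,Y_n$ of iterated commutators with this property: the $Y_i$ of length at most $l$ span the same space as all commutators of length at most $l$. Put
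\[
Y^\alpha=Y_1^{\alpha_1}\cdots Y_n^{\alpha_n},\qquad|\alpha|=\sum_i\alpha_i\,\mathrm{length}(Y_i).
\]
By commuting factors, any product of commutators of total length $l$ can be written as $\sum_{|\beta|\le l}c_\beta Y^\beta$ with smooth $c_\beta$. We may therefore identify $J_xF$ with the polynomial
\[
\sum_{|\alpha|\le m}Y^\alpha F(x)\,u^\alpha/\alpha!.
\]
These polynomials form a space $\PP=\PP_0\oplus\dots\oplus\PP_m$ of dimension $D$, graded by the weight $|\alpha|$. By Leibniz's rule, $J_x(gF)$ is the product of $J_xg$ and $J_xF$, truncated at weight $m$.

Give $\PP$ the Euclidean norm of the coefficients. Let $\pi_l,\pi_{\le l},\pi_{>l}$ be the projections defined by the grading. For $0<r\le1$ put
\[
|P|_r^2=\sum_lr^{2(l-m)}|\pi_lP|^2,\qquad\|F\|_r=\sup_x|J_xF|_r.
\]
These norms are nonincreasing in $r$, and $\|F\|_1$ is equivalent to $\|F\|$. For a scalar jet $g$ put $\langle g\rangle_r=r^m|g|_r$. Then $|gP|_r\lesssim\langle g\rangle_r|P|_r$.

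Let $d(x,y)$ be the infimum of the time needed to travel from $x$ to $y$ along integral curves of the $\pm X_j$. We use two standard facts about small balls.
\begin{itemize}
\item Lebesgue measure is doubling \cite{NSW}.
\item There is a smooth \emph{bump function} $0\le\theta\le1$, equal to $1$ on $B(x,r)$ and supported in $B(x,2r)$, with $|Y^\beta\theta|\le C_\beta r^{-|\beta|}$ \cite{NS}.
\end{itemize}
After multiplying $X$ by a small constant, these facts hold for all balls of radius at most $100$ centered in $B(\Omega_0,100)$, and these balls are relatively compact in $\Omega$.

\subsection{Elementary Inequalities}

Let $d(x,y)\lesssim r\le1$. Integrating repeatedly along a path from $x$ to $y$ gives Taylor's inequality
\begin{equation}\label{tay}
|J_yF|_r\lesssim|J_xF|_r+\sup\{|J_zF|_1:d(x,z)\le2d(x,y)\}.
\end{equation}
Hence, for a bump function of radius comparable to $r$ and at distance $\lesssim r$ from $x$,
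\begin{equation}\label{cut}
\|\theta F\|_r\lesssim|J_xF|_r+\|F\|_1.
\end{equation}

When $P\in\PP$ is regarded as a jet at $x$, let $\hat P$ be the ordinary polynomial on $\R^n$ of degree at most $m$ with $Y^\alpha\hat P(x)=\partial^\alpha P(0)$ whenever $\alpha_1+\dots+\alpha_n\le m$. It exists because the $Y_i$ form a frame. It is linear in $P$ and satisfies $J_x\hat P=P$ and $|Y^\beta\hat P|\le C_\beta|P|_1$. By \eqref{tay}, for $d(x,y)\lesssim r\le1$ and all $\beta$,
\begin{equation}\label{rep}
|Y^\beta\hat P(y)|\le C_\beta r^{m-|\beta|}|P|_r,\qquad|J_y\hat P-P|_r\lesssim\frac{d(x,y)}r|P|_r.
\end{equation}
The second bound follows by integrating the first. If $P=J_xF$, then also
\begin{equation}\label{tay2}
|J_yF-J_y\hat P|_r\lesssim\sup\{|J_zF|_1:d(x,z)\le2d(x,y)\}\le\|F\|_1.
\end{equation}

Let $R$ be a $1$-Lipschitz function with values in $[0,1]$. Choose a maximal set of points $z\in B(\Omega_0,5)\cap\{R>0\}$ for which the balls $B(z,R(z)/100)$ are disjoint. The closed balls $B_z$ of radius $R(z)/10$ about these points have bounded overlap. The usual construction gives smooth functions $\theta_z\ge0$, supported in $B_z$, with $|Y^\beta\theta_z|\le C_\beta R(z)^{-|\beta|}$ and $\sum\theta_z=1$ on $B(\Omega_0,5)\cap\{R>0\}$. We call this the \emph{partition associated with $R$}. At points $x$ of that set,
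\begin{equation}\label{patch}
\Big|J_x\Big(\sum_z\theta_zF_z-G\Big)\Big|_{R(x)}\lesssim\max_{z:\,x\in B_z}|J_x(F_z-G)|_{R(x)}.
\end{equation}

\subsection{Whitney Fields}

The first lemma is the classical Whitney theorem in our setting; compare \cite{W1,VP}.

\begin{lem}\label{whit}
Let $K\subset\Omega_0$ be compact and $\rho\le1$. For a family of jets $(P_x)_{x\in K}$ put
\[
\eta(t)=\sup\{|P_y-J_y\hat P_x|_{d(x,y)}:0<d(x,y)\le t\},\qquad M=\sup_K|P_x|_\rho+\eta(\rho).
\]
If $M<\infty$ and $\eta(t)\to0$ as $t\to0$, there is $F\in C^m_X$, linear in $(P_x)$, with $J_xF=P_x$ on $K$ and $\|F\|_\rho\lesssim M$.
\end{lem}

\begin{proof}
Use the partition associated with $R=\min(\rho,d(\cdot,K))$. If $R(z)<\rho$, let $F_z=\hat P_b$ for a point $b\in K$ nearest to $z$. Otherwise let $F_z=0$. Put $F=\sum\theta_zF_z$ off $K$ and $F(x)=P_x(0)$ on $K$.

Where $R\ge\rho/10$ we have $|J_xF|_\rho\lesssim M$. Now let $a\in K$, $x\notin K$ and $t=d(x,a)\le\rho/10$. Apply \eqref{patch} with $G=\hat P_b$, where $b\in K$ is nearest to $x$, and then compare $\hat P_b$ with $\hat P_a$. By \eqref{tay},
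\[
|J_xF-J_x\hat P_a|_t\lesssim\eta(10t)+tM.
\]
The same holds for $x\in K$ with $P_x$ in place of $J_xF$. Let $F_\bi$ equal $X_\bi F$ off $K$ and $X_\bi\hat P_a(a)$ at $a\in K$. Then $F_\bi-X_\bi\hat P_a=o(d(\cdot,a)^{m-|\bi|})$ at each $a\in K$. So the $F_\bi$ are continuous and are the successive derivatives of $F$ along the flows. The norm bound follows from the same estimates.
\end{proof}

The next lemma says that vanishing of one factor makes up for missing derivatives of the other. For scalar $a\in C^{m-i}_X$, put $[a]_r=\max_{|\beta|\le m-i}r^{|\beta|}\sup|Y^\beta a|$, and let $J_xa$ be its jet of order $m-i$.

\begin{lem}\label{prod}
Let $S\subset\Omega_0$ be finite, $0\le i\le m$ and $r\le1$. Suppose that $\psi\in C^m_X$ and $\pi_{<i}J_x\psi=0$ on $S$. Then there is $G\in C^m_X$ with $J_xG=J_xa\cdot J_x\psi$ on $S$ and
\[
\|G\|_r\lesssim M:=[a]_r\big(\max_S|J_x\psi|_r+\|\psi\|_1\big).
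\]
\end{lem}

\begin{proof}
Put $a_x=\widehat{J_xa}$ and $P_x=J_x(a_x\psi)$. Then $|P_x|_r\lesssim M$. Let $x,y\in S$ and $0<t=d(x,y)\le r$. By \eqref{tay}--\eqref{tay2}, $|J_y\hat P_x-J_y(a_x\psi)|_t\lesssim M$. Also $P_y-J_y(a_x\psi)=g\,J_y\psi$, where $g$ is the jet of order $m-i$ of $a-a_x$ at $y$. Taylor's inequality of that order gives $\langle g\rangle_t\lesssim(t/r)^{m-i}[a]_r$, while $|J_y\psi|_t\le(r/t)^{m-i}|J_y\psi|_r$. Now apply Lemma \ref{whit}.
\end{proof}

\section{Structure of the Proof}

\subsection{Plan for the Proof}

Let $E\subset\Omega_0$ be finite. For $x\in E$, let $\mu_x:\PP\to[0,\infty]$ be a seminorm, with infinite values allowed, such that
\begin{equation}\label{mod}
\mu_x(gP)\le|g(0)|\,\mu_x(P)\quad\text{for scalar jets $g$, whenever }\mu_x(P)<\infty.
\end{equation}
One example is $\mu(x)|P(0)|$. Another is the function equal to $0$ on a submodule and $\infty$ elsewhere. For data $f=(f_x)\in\PP^E$ define
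\[
\mathcal J_r(F,f;S)=\|F\|_r+\max_{x\in S}\mu_x(J_xF-f_x),\qquad M^k_r(f)=\max_{S\subset E,\,|S|\le k}\inf_F\mathcal J_r(F,f;S).
\]
Our goal through Section \ref{s6} is the following.

\begin{prop}\label{fin}
There is a universal $k_*$ such that, for each $r\le1$, some linear map $T$ satisfies $\mathcal J_r(Tf,f;E)\lesssim M_r^{k_*}(f)$.
\end{prop}

For $y\in E$ put
\[
\NN^k_y(f,P)=\max_{S\subset E,\,|S|\le k}\inf\{\mathcal J_1(F,f;S):J_yF=P\},\qquad\NN^k_y(P)=\NN^k_y(0,P).
\]
This is a seminorm in $(f,P)$, possibly infinite, and it is at least $|P|_1$.

\begin{lem}\label{basic}
Let $x,y\in E$ be distinct and $r\le1$.
\begin{enumerate}
\item[(a)] Let $p$ be a possibly infinite seminorm on $\PP^E\times\PP$ with $\inf_Pp(f,P)<\infty$ for all $f$. There is a linear map $\xi$ with $p(f,\xi f)\lesssim\inf_Pp(f,P)$.
\item[(b)] There is $Q_y$, linear in $f$, with $\NN^k_y(f,Q_y)+|Q_y|_r\lesssim M_r^{(D+1)k}(f)$.
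\item[(c)] For each jet $P$ at $x$ there is a jet $P'$ at $y$ with
\[
\NN^k_y(f,P')+|P'-J_y\hat P|_{d(x,y)}\lesssim\NN_x^{(D+1)k}(f,P).
\]
\item[(d)] $\NN^k_y(gP)\lesssim\langle g\rangle_r\big(\NN^k_y(P)+|P|_r\big)$ for scalar jets $g$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) In the space $\{p<\infty\}$, the pairs $(0,P)$ form a subspace of dimension at most $D$. By the Hahn--Banach theorem it is the range of a projection of norm at most $D$. The complementary projection has the form $(f,P)\mapsto(f,\xi f)$.

(b) Let $M>M_r^{(D+1)k}(f)$. Any $D+1$ of the convex sets $\{J_yF:\mathcal J_r(F,f;S)<M\}$, $|S|\le k$, have a common point. By Helly's theorem they all do. Now use (a).

(c) Argue as in (b) with $r=1$, allowing only functions with $J_xF=P$, and use \eqref{tay2}.

(d) Replace $F$ by $\theta\hat gF$, where $\theta$ is a bump function for $B(y,r)$. Then use \eqref{cut}, \eqref{rep} and \eqref{mod}.
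\end{proof}

\subsection{Order Relation on Labels}

Consider graded subspaces $W=W_0\oplus\dots\oplus W_{m-1}$ with $W_l\subset\PP_l$. List the possible vectors $(\dim W_0,\dots,\dim W_{m-1})$ in increasing lexicographic order and number them $1,\dots,\Lambda$. The \emph{label} of $W$ is the number of its vector. Put $A_j=(2D)^j$ and $k_j=(D+1)^{2(\Lambda+1-j)}$. We write $\lambda$ for the orthogonal projection onto $W$.

\begin{define}
A point $y\in E$ \emph{has label $j$ at scale $r$} if there is a $W$ of label $j$ such that, for each $l<m$ and $w\in W_l$, some $P\in\PP$ satisfies
\begin{equation}\label{lab}
\lambda\pi_{\le l}P=w,\qquad|\pi_lP|\le A|w|,\qquad\NN^k_y(P)+|\pi_{>l}P|_r\le\delta|w|_r,
\end{equation}
with $(A,k,\delta)=(A_j,k_j,1)$.
\end{define}

A point may have several labels, and every point has label $1$. If \eqref{lab} holds and $0<t\le1$, then it holds with $(tr,t\delta)$ in place of $(r,\delta)$. Thus labels persist at smaller scales. They also persist when $E$ is replaced by a subset.

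\begin{lem}\label{trans}
Let $W$ have label $j$. Suppose that \eqref{lab} is solvable for all $l$ and $w\in W_l$ with $A=A_{j+1}$, $k=k_{j+1}$ and $\delta=1/(3A_{\Lambda+1})$. Suppose also that $y$ has no label greater than $j$ at scale $r$. Then, for $0\le i<m$,
\begin{equation}\label{tr}
\lambda\pi_{\le i}P=0\quad\Longrightarrow\quad|P|_r\lesssim\NN_y^{k_{j+1}}(P)+|\pi_{>i}P|_r.
\end{equation}
\end{lem}

\begin{proof}
Let $\lambda\pi_{\le l}P=0$ and $v=\pi_lP$. Suppose that
\[
\NN_y^{k_{j+1}}(P)+|\pi_{>l}P|_r<\delta|v|_r.
\]
Then $v\ne0$ and $v\perp W_l$. Form $W'$ by keeping $W_0,\dots,W_{l-1}$, adding $v$ to $W_l$, and discarding the higher summands. Its label exceeds $j$.

For $w\in W_l$, let $P_w$ solve \eqref{lab}, and let $t_wv$ be its orthogonal projection onto $\R v$. Then $|t_wv|\le A_{j+1}|w|$. The polynomial $P_w+(t-t_w)P$ solves \eqref{lab} for $W'$ and $w+tv$, with parameters $(A_{j+1},k_{j+1},1)$. The conditions in weights below $l$ are unchanged. So $y$ has the label of $W'$, a contradiction.

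Hence, if $\lambda\pi_{\le i}P=0$, then $\delta|\pi_lP|_r\le\NN_y^{k_{j+1}}(P)+|\pi_{>l}P|_r$ for every $l\le i$. Use this successively for $l=i,i-1,\dots,0$.
\end{proof}

\subsection{The Induction}

\begin{lem}[Main Lemma for $j$]
Suppose that each point of $E$ has a label at least $j$ at scale $\rho_0\le1$. Then some linear map $T$ satisfies $\mathcal J_{\rho_0}(Tf,f;E)\lesssim M^{k_j}_{\rho_0}(f)$.
\end{lem}

The case $j=1$ is Proposition \ref{fin}. For $j=\Lambda+1$ the set $E$ is empty. We now fix $j\le\Lambda$ and assume the Main Lemma for $j+1$.

Let $\e>0$ be a small universal constant, to be fixed in Lemma \ref{boot}, and put $\rho=\e\rho_0$. Using \eqref{mod} and the partition associated with $R\equiv\e\rho$, we may assume that $\operatorname{diam}E\le\e\rho$. It also suffices to prove the estimate at scale $\rho$. These two reductions cost a factor depending on $\e$. From here until $\e$ is fixed, all constants are independent of $\e$.

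If every point has a label greater than $j$ at scale $\rho$, the inductive hypothesis applies. Otherwise fix $x_0\in E$ with no such label. It has label $j$ at scale $\rho_0$, and we fix a corresponding $W$. Write
\[
\NN_y=\NN_y^{k_{j+1}},\qquad\NN_y^+=\NN_y^{(D+1)k_{j+1}}.
\]

\subsubsection*{Auxiliary Polynomials}

Choose an orthogonal basis $(w_\nu)$ of $W$ with $w_\nu\in W_{l_\nu}$ and $|w_\nu|_\rho=1$. Let $\Phi_\nu$ solve \eqref{lab} at $x_0$ for $w_\nu$, with $r=\rho$ and parameters $(A_j,k_j,\e)$. Lemma \ref{trans} bounds its components of weight below $l_\nu$. Thus
\begin{equation}\label{aux0}
|\Phi_\nu|_\rho\lesssim1,\qquad|\lambda\Phi_\nu-w_\nu|_\rho\le\e,\qquad\|\hat\Phi_\nu\|_1\lesssim\NN^{k_j}_{x_0}(\Phi_\nu)\le\e.
\end{equation}
By Lemma \ref{basic}(c) and \eqref{rep}, each $y\in E$ has jets $\Phi_{\nu,y}$ with
\begin{equation}\label{aux}
\NN_y^+(\Phi_{\nu,y})+|\Phi_{\nu,y}-J_y\hat\Phi_\nu|_\rho+|\Phi_{\nu,y}-\Phi_\nu|_\rho\lesssim\e.
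\end{equation}

\section{The Calder\'on--Zygmund Decomposition}

For $y\in E$, let $r_y$ be the supremum of the scales $r\le\rho$ at which $y$ has a label greater than $j$. Put $r_y=0$ if there are none.

\begin{lem}\label{cz1}
The implication \eqref{tr} holds for our fixed $W$ whenever $y\in E$ and $r_y<r\le\rho$.
\end{lem}

\begin{proof}
By \eqref{aux0} and \eqref{aux}, a matrix within $C\e$ of the identity transforms the $\Phi_{\nu,y}$ into jets $\Phi'_\nu$ with $\lambda\Phi'_\nu=w_\nu$. These jets still satisfy \eqref{aux}. For $w=\sum t_\nu w_\nu\in W_l$, the jet $\sum t_\nu\Phi'_\nu$ solves \eqref{lab} at $y$, at every scale $r\le\rho$, with
\[
A=\sqrt D\,(A_j+C\e)\le A_{j+1},\qquad k=k_{j+1},\qquad\delta=C\e.
\]
Apply Lemma \ref{trans}.
\end{proof}

Fix $t_0>0$ smaller than the distance between any two points of $E$. Let $(B_z,\theta_z)$ be the partition associated with
\[
R(x)=\min\Big\{\rho,\ t_0+\min_{y\in E}\big(r_y+d(x,y)\big)\Big\}.
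\]

\begin{lem}\label{cz2}
For each $z$ there is a linear map $T_z$, acting on data $g$ on $E\cap B_z$, with
\[
\mathcal J_{R(z)}(T_zg,g;E\cap B_z)\lesssim M_{R(z)}^{k_{j+1}}(g).
\]
\end{lem}

\begin{proof}
If $E\cap B_z$ is empty, take $T_z=0$. If it is $\{y\}$, use Lemma \ref{basic}(a) to choose $P$ nearly minimizing $|P|_{R(z)}+\mu_y(P-g_y)$, and multiply $\hat P$ by a bump function for $B(y,R(z))$.

If it has at least two points, then $t_0\le R(z)/5$. Each $y\in E\cap B_z$ satisfies $R(z)\le t_0+r_y+R(z)/10$, so $r_y>R(z)/2$. The Main Lemma for $j+1$ therefore applies at scale $R(z)/2$.
\end{proof}

\section{Optimal Whitney Field}\label{s5}

For $t>0$ and a field $\vec P=(P_y)_{y\in E}$ put
\[
s_t(y,y')=\min\{\rho,\ t+r_y+r_{y'}+d(y,y')\},
\]
\[
\|\vec P\|_{(t)}=\max_y|P_y|_\rho+\max_{y,y'}|P_y-J_y\hat P_{y'}|_{s_t(y,y')}.
\]
Call $\vec Q$ \emph{$M$-admissible} if $|Q_y|_\rho\le M$ for all $y$ and, whenever $y\ne y'$, we can write
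\[
Q_y-J_y\hat Q_{y'}=U+V,\qquad\NN_y(U)\le M,\qquad|V|_{d(y,y')}\le M.
\]
Such a field is compatible except for jets that the data do not detect. The next lemma removes that ambiguity.

\begin{lem}\label{proj}
There is a universal $c_0>0$ with the following property. Let $\e\le c_0$ and $t>0$, and suppose that there are fields $(\varphi_{\nu,y})_{y\in E}$ with
\begin{equation}\label{hyp}
\max_y\NN_y(\varphi_{\nu,y})+\big\|(\varphi_{\nu,y}-J_y\hat\Phi_\nu)_y\big\|_{(t)}\le c_0\quad\text{for all }\nu.
\end{equation}
Then there are linear maps $\Pi_y:\PP\to\PP$ with $\NN_y(Q-\Pi_yQ)\lesssim|Q|_\rho$, such that $\|(\Pi_yQ_y)_y\|_{(t)}\lesssim M$ for every $M$-admissible $\vec Q$.
\end{lem}

\begin{proof}
\emph{Definition of $\Pi_y$.} Define differential operators $\ell_\nu$ by
\[
\lambda J_x(\rho^mF)=\sum_\nu\ell_\nu F(x)\,w_\nu.
\]
Thus $\ell_\nu$ is a combination, with bounded constant coefficients, of the operators $\rho^{|\alpha|}Y^\alpha$, $|\alpha|=l_\nu$, applied to components of $F$.

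Fix $y$ and put $\phi_\nu=\rho^{-m}\hat\varphi_{\nu,y}$. By \eqref{rep}, \eqref{aux0} and \eqref{hyp}, the matrix $(\ell_\nu\phi_{\nu'})$ is within $1/2$ of the identity in operator norm on $B^*=B(x_0,10\e\rho)$, if $c_0$ is small. So for smooth $F$ and $0\le i<m$, there are unique scalar functions $c^i_\nu(F)$ on $B^*$, indexed by $l_\nu\le i$, with
\[
\sum_{l_{\nu'}\le i}c^i_{\nu'}(F)\,\ell_\nu\phi_{\nu'}=\ell_\nu F\qquad(l_\nu\le i).
\]
Define linear differential operators on $B^*$ by
\begin{equation}\label{rec}
\mathcal D_0F=F,\qquad\mathcal D_{i+1}F=\mathcal D_iF-\sum_{l_\nu\le i}c^i_\nu(F)\,\mathcal D_i\phi_\nu.
\end{equation}
For a jet $Q$ at $y$, put $\Pi_yQ=J_y\mathcal D_m\hat Q$.

\emph{Orders of vanishing.} Fix $y'\in E$ and put $s=s_t(y,y')$. For a smooth function near $y$ and $0\le i\le m$, write $F\in O_i$ if
\[
|Y^\beta F(y)|\le C_\beta\,\rho^{-|\beta|}(s/\rho)^{(i-|\beta|)_+}\quad\text{for all }\beta,
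\]
with universal $C_\beta$. The constants may change in each of the boundedly many steps below. Orders add under multiplication, up to the maximum $m$, and $\rho^{|\alpha|}Y^\alpha$ maps $O_l$ to $O_{(l-|\alpha|)_+}$. By \eqref{rep}, $\phi_\nu\in O_0$. Hence $c^i_\nu$ maps $O_l$ to $O_{(l-i)_+}$. A function $F\in O_0$ lies in $O_i$ exactly when $|\rho^mJ_yF|_s\lesssim(s/\rho)^{i-m}$.

Call $F$ \emph{null} if $F\in O_0$ and $\NN_y(\rho^mJ_yF)\lesssim1$. The $\phi_\nu$ are null. By Lemma \ref{basic}(d), multiplication by scalar functions in $O_0$ preserves null functions. Furthermore, for $i<m$,
\begin{equation}\label{van}
F\text{ null and }\ell_\nu F(y)=0\text{ for all }l_\nu\le i\quad\Longrightarrow\quad F\in O_{i+1}.
\end{equation}
This is trivial if $s=\rho$. Otherwise $s>r_y$, and it follows from Lemma \ref{cz1}.

We claim, for $0\le i\le m$:
\begin{enumerate}
\item[(i)] $\mathcal D_i$ maps each $O_l$ to itself;
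\item[(ii)] $F-\mathcal D_iF$ is null for every $F\in O_0$;
\item[(iii)] $\mathcal D_i$ maps null functions into $O_i$.
\end{enumerate}
These are clear for $i=0$. Assume them for some $i<m$. Then $\mathcal D_i\phi_\nu$ is null and lies in $O_i$, so \eqref{rec} gives (i) and (ii) for $i+1$.

To prove (iii), observe that $\mathcal D_{i+1}\phi_\nu=0$ when $l_\nu\le i$. If $F$ is null, then \eqref{van} shows that
\[
\tilde F=F-\sum_{l_\nu\le i}c^i_\nu(F)(y)\,\phi_\nu\in O_{i+1}.
\]
The coefficients here are constants. Therefore $\mathcal D_{i+1}F=\mathcal D_{i+1}\tilde F$, which lies in $O_{i+1}$ by (i). This proves the claim. In particular,
\[
|\Pi_yQ|_\rho+\NN_y(Q-\Pi_yQ)\lesssim|Q|_\rho.
\]

\emph{Comparison of two points.} Let $\phi'_\nu$, $c'^{\,i}_\nu$ and $\mathcal D'_i$ be the objects built at $y'$. We continue to measure orders at $y$. By \eqref{hyp}, \eqref{aux0} and \eqref{tay2}, $\phi'_\nu-\phi_\nu\in O_m$. The matrices that define $c^i$ and $c'^{\,i}$ thus differ by entries in $O_{m-i}$, and so do their inverses. Hence $c'^{\,i}_\nu(F)-c^i_\nu(F)\in O_{m-i}$ for $F\in O_0$. We claim that
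\begin{equation}\label{cmp}
\mathcal D'_iF-\mathcal D_iF\in O_m\qquad(F\in O_0).
\end{equation}
If this holds for $i$, then by (i),
\[
\mathcal D'_i\phi'_\nu-\mathcal D_i\phi_\nu=(\mathcal D'_i-\mathcal D_i)\phi'_\nu+\mathcal D_i(\phi'_\nu-\phi_\nu)\in O_m.
\]
Corresponding summands in \eqref{rec} differ by
\[
c'^{\,i}_\nu(F)\,(\mathcal D'_i\phi'_\nu-\mathcal D_i\phi_\nu)+\big(c'^{\,i}_\nu(F)-c^i_\nu(F)\big)\mathcal D_i\phi_\nu.
\]
By (iii), this lies in $O_0O_m+O_{m-i}O_i\subset O_m$. So \eqref{cmp} follows by induction.

Now let $\vec Q$ be $1$-admissible, and put $F=\rho^{-m}\hat Q_y$ and $F'=\rho^{-m}\hat Q_{y'}$. Since $s\ge d(y,y')$, the function $\rho^{-m}\hat V$ from the definition of admissibility is in $O_m$, and $F-F'-\rho^{-m}\hat V$ is null. By (i), (iii) and \eqref{cmp}, $\mathcal D_mF-\mathcal D'_mF'\in O_m$. That is,
\[
|\Pi_yQ_y-J_y\mathcal D'_m\hat Q_{y'}|_s\lesssim1.
\]
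The function $\mathcal D'_m\hat Q_{y'}$ has jet $\Pi_{y'}Q_{y'}$ at $y'$. Its jets are bounded in $|\cdot|_\rho$ on $B^*$, by \eqref{rep}. Applying \eqref{tay2} to it completes the proof.
\end{proof}

\begin{lem}\label{boot}
If $\e$ is small enough, then fields satisfying \eqref{hyp} exist for every $t>0$.
\end{lem}

\begin{proof}
For each $\nu$, the field $Q_{\nu,y}=\Phi_{\nu,y}-J_y\hat\Phi_\nu$ is $C\e$-admissible. This follows from \eqref{aux}, from Lemma \ref{basic}(c), and from \eqref{tay2} applied to $\hat\Phi_\nu$.

For $t\ge\rho$, take $\varphi_{\nu,y}=\Phi_{\nu,y}$. Suppose that \eqref{hyp} holds for some $t$, and let $\Pi_y$ be given by Lemma \ref{proj}. Put
\[
\tilde\varphi_{\nu,y}=J_y\hat\Phi_\nu+\Pi_yQ_{\nu,y}=\Phi_{\nu,y}-(Q_{\nu,y}-\Pi_yQ_{\nu,y}).
\]
For these fields the left side of \eqref{hyp} is at most $C_1\e$, where $C_1$ is independent of $t$ and $\e$. Replacing $t$ by $t/2$ increases it by a factor of at most $2^m$. We now fix $\e$ so that $2^mC_1\e\le c_0$ and all earlier smallness conditions hold. Then the new fields satisfy \eqref{hyp} on $[t/2,t]$, and we iterate.
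\end{proof}

\section{Proof of the Main Lemma}\label{s6}

Put $M=M_\rho^{k_j}(f)$. Lemma \ref{basic}(b) gives jets $Q_y$, linear in $f$, with $\NN^+_y(f,Q_y)+|Q_y|_\rho\lesssim M$. By Lemma \ref{basic}(c), they form a $CM$-admissible field. Apply Lemmas \ref{boot} and \ref{proj} with $t=t_0$, and put $P_y=\Pi_yQ_y$. The maps $\Pi_y$ do not depend on $f$, so $P_y$ is linear in $f$. We have
\begin{equation}\label{field}
\NN_y(f,P_y)\lesssim M,\qquad\|\vec P\|_{(t_0)}\lesssim M.
\end{equation}

If $R(z)=\rho$, put $G_z=0$. Otherwise choose $y=y(z)$ with $R(z)=t_0+r_y+d(z,y)$, and put $G_z=\hat P_y$. For $x\in B_z\cap B_{z'}$ we have
\begin{equation}\label{comp}
|J_xG_z|_\rho+|J_x(G_z-G_{z'})|_{R(x)}\lesssim M.
\end{equation}
Indeed, if $R(z)$ or $R(z')$ equals $\rho$, this follows from \eqref{rep}. Otherwise $s_{t_0}(y(z),y(z'))\lesssim R(x)$, and we use \eqref{field} and \eqref{tay}.

Let $g^z=(f_x-J_xG_z)_{x\in E\cap B_z}$. We claim that $M^{k_{j+1}}_{R(z)}(g^z)\lesssim M$. This is clear if $R(z)=\rho$. Otherwise let $S\subset E\cap B_z$ with $|S|\le k_{j+1}$. By \eqref{field}, the infimum of $\mathcal J_1(F,f;S)$ over $F$ with $J_{y(z)}F=P_{y(z)}$ is at most $CM$. Multiply $F-G_z$ by a bump function for $B(z,R(z))$ and apply \eqref{cut}. This proves the claim.

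Define
\[
Tf=\sum_z\theta_z\,(G_z+T_zg^z).
\]
Lemma \ref{cz2}, \eqref{comp} and \eqref{patch} give $\|Tf\|_\rho\lesssim M$. Lemma \ref{cz2} and \eqref{mod} give $\mu_x(J_xTf-f_x)\lesssim M$ on $E$. This proves the Main Lemma, and with it Proposition \ref{fin}.\qed

\section{Sections of Stable Bundles}\label{s7}

Now $E$ is compact. Call a bundle \emph{stable} if each of its jets satisfies \eqref{gl} for all finite $S\subset E\cap V$, with no bound on $|S|$. We record four facts.
\begin{enumerate}
\item Condition \eqref{gl} does not depend on the choice of $G$ with $J_xG=P$. Indeed, if $J_xG=0$ and $\theta_r$ is a bump function for $B(x,r)$, then $\|\theta_rG\|_1\to0$ by \eqref{tay}.
\item Unions, sums, differences and restrictions of stable bundles are stable. So are their products with functions in $C^\infty_c(\Omega)$. In particular, every bundle has a largest stable sub-bundle.
\item If $I$ is a stable bundle of subspaces, each function $\dim\pi_{\le l}I_x$ is lower semicontinuous. This follows from \eqref{gl} with $|S|=1$.
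\item For a stable bundle $H$ of cosets of submodules, the quantity
\[
\|H\|_r=\sup_{S\subset E\text{ finite}}\inf\{\|F\|_r:F\text{ is a section on }S\}
\]
is finite. This follows from compactness and a partition of unity.
\end{enumerate}

\begin{prop}\label{sec}
Let $I$ be a stable bundle of submodules over $E$, and let $\rho\le1$. There is a linear map $T$ on the space of stable bundles $H=(f_x+I_x)$ such that $TH$ is a section on $E$ and $\|TH\|_\rho\lesssim\|H\|_\rho$.
\end{prop}

We call such a map a \emph{solution at scale $\rho$}. The first step shows that it suffices to work at scales that are small in a way depending on $I$.

\begin{lem}\label{loc}
Suppose that each point of $E$ has a compact neighborhood $E_0$ in $E$ such that, for all sufficiently small $r$, there is a solution on $E_0$ at scale $r$ with constant $C_0$. Then for each $\rho\le1$ there is a solution on $E$ at scale $\rho$ with constant $C(1+C_0)$.
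\end{lem}

\begin{proof}
Cover $E$ by the interiors of finitely many such sets. Use the partition associated with $R\equiv r$. Take $r\le\rho$ so small that the local solutions exist and each $E\cap B_z$ lies in one of the sets. For finite $S\subset E$ let
\[
\sigma(z,S)=\{J_zG:\|G\|_1\le1,\ G\text{ is a section of $I$ on }S\}.
\]
These bounded sets decrease as $S$ grows. By compactness, there is a finite $S_0$ such that
\[
\sigma(z,S_0)\subset\sigma(z,S)+\{P:|P|_r\le1\}\quad\text{for all $z$ and all finite }S.
\]
Proposition \ref{fin} gives a section $F_0$ of $H$ on $S_0$, linear in $H$, with $\|F_0\|_\rho\lesssim\|H\|_\rho$.

Let $M>\|H\|_\rho$ and let $S\supset S_0$ be finite. Choose a section $F$ on $S$ with $\|F\|_\rho\le M$. Then $F-F_0$ is a section of $I$ on $S_0$. So there are sections $G_z$ of $I$ on $S$ with
\[
\|G_z\|_1+|J_z(F-F_0-G_z)|_r\lesssim M.
\]
By \eqref{cut}, $\sum\theta_z(F-F_0-G_z)$ is a section of $H-JF_0$ on $S$, with $\|\cdot\|_r\lesssim M$. Hence $\|H-JF_0\|_r\lesssim\|H\|_\rho$. Apply the local solutions to $H-JF_0$, patch them with the $\theta_z$, and add $F_0$.
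\end{proof}

\begin{proof}[Proof of Proposition \ref{sec}]
Put $\kappa(x)=\sum_{l=0}^m\dim\pi_{\le l}I_x$. We prove the proposition under the assumptions $\dim I_x\le\Delta$ and $\kappa(x)\ge\kappa_0$ on $E$. We use upward induction on $\Delta$ and, for fixed $\Delta$, downward induction on $\kappa_0$. For $\kappa_0>(m+1)D$ the set $E$ is empty. The number of steps is bounded, so the constants remain universal.

If $\Delta=0$, apply Lemma \ref{whit}. There $M\lesssim\|H\|_\rho$, by \eqref{tay2}. By stability, the data at any two points close enough to $a\in E$ are jets of a function arbitrarily close to the smooth function $\hat f_a$. With compactness, this gives $\eta(t)\to0$.

Let $\Delta\ge1$. We verify the hypothesis of Lemma \ref{loc} at $x_0\in E$, with universal $C_0$. If $\kappa(x_0)>\kappa_0$, the same holds nearby and the inner induction applies.

So suppose that $\kappa(x_0)=\kappa_0$. Let $E_0$ be a small compact neighborhood of $x_0$ in $E$, and put $K=E_0\cap\{\kappa=\kappa_0\}$. By semicontinuity, $K$ is compact and each $\dim\pi_{\le l}I_y$ is constant on $K$. Below, $H$ is restricted to $E_0$, and $r$ is small depending on $x_0$, $E_0$ and $I$.

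\emph{Step 1: a solution on $K$.} If $I=0$ on $K$, use the case $\Delta=0$. Otherwise let $i$ be least with $\pi_iI_{x_0}\ne0$. Then $\pi_{<i}I_y=0$ on $K$. Choose $\Phi\in I_{x_0}$ with $|\pi_i\Phi|=1$. Let $\ell(P)$ be the inner product of $P$ with $\pi_i\Phi$, and write $\ell F(x)=\ell(J_xF)$. For $y\in K$ and $P\in I_y$ we have $\ell(gP)=g(0)\ell(P)$. So $I_y\cap\ker\ell$ is a submodule, and it has dimension less than $\Delta$ if $E_0$ is small.

Let $I^*$ and $H^*$ be the largest stable sub-bundles over $K$ of $I\cap\ker\ell$ and $H\cap\ker\ell$. We show that $H^*$ has nonempty fibers and that $\|H^*\|_r\lesssim\|H\|_r$. For $y\in K$, let $H^\circ_y$ be the set of jets
\[
J_y\Big(G-\frac{\ell G}{\ell\psi}\,\psi\Big),\qquad G,\psi\text{ smooth},\quad J_yG\in H_y,\quad J_y\psi\in I_y,\quad\ell\psi(y)\ne0.
\]
This is a nonempty subset of $H_y\cap\ker\ell$. Since $\pi_{<i}J_y\psi=0$, the displayed jet involves only the jet of order $m-i$ of $\ell G/\ell\psi$. It therefore depends only on $J_yG$ and $J_y\psi$, and makes sense for $G,\psi\in C^m_X$.

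The bundle $H^\circ$ is stable. To see this, take $y,G,\psi$ as above. Let $\chi$ be a smooth cutoff, equal to $1$ near $y$, with $\ell\psi\ne0$ on its support. For finite $S\subset K$ close to $y$, choose sections $G'$ of $H$ and $\psi'$ of $I$ on $S$, close in norm to $G$ and $\psi$. Then $a'=\chi\,\ell G'/\ell\psi'$ is close in $C^{m-i}_X$ to the smooth function $a=\chi\,\ell G/\ell\psi$. Lemma \ref{prod} gives a function $G''$ of small norm with jets $J_x(a'-a)J_x\psi'$ on $S$. Then $G'-a\psi'-G''$ is a section of $H^\circ$ on $S$, close to $G-a\psi$. Thus $H^\circ\subset H^*$.

For the norm, fix a smooth cutoff $0\le\chi\le1$, equal to $1$ near $E_0$, with $\ell\hat\Phi\ge3/4$ on its support. Let $S\subset K$ be finite and let $F$ be a section of $H$ on $S$. Since $E_0$ is small, $I$ has a section $\psi$ on $S$ so close to $\hat\Phi$ that $\ell\psi\ge1/2$ on the support of $\chi$ and $|\pi_iJ_x\psi|\le2$ on $S$. For small $r$, uniformly in $S$,
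\[
[\chi\,\ell F/\ell\psi]_r\lesssim r^{m-i}\|F\|_r,\qquad\max_S|J_x\psi|_r+\|\psi\|_1\lesssim r^{i-m}.
\]
These constants are universal. Indeed, the derivatives of $\chi/\ell\psi$ and, when $i<m$, the remaining contributions of $\psi$ enter with an extra positive power of $r$. When $i=m$, we have $|\Phi|=1$. By Lemma \ref{prod}, $H^\circ$ has a section on $S$ with $\|\cdot\|_r\lesssim\|F\|_r$. So $\|H^*\|_r\lesssim\|H\|_r$.

By fact 2 and maximality, $I^*$ consists of submodules, $H^*_y$ is a coset of $I^*_y$, and $H\mapsto H^*$ is linear. The outer induction now gives a section $F_1$ of $H$ on $K$, linear in $H$, with $\|F_1\|_r\lesssim\|H\|_r$.

\emph{Step 2: a solution on $E_0$.} Put $\tilde H=H-JF_1$. Then $\tilde H_y=I_y$ on $K$ and $\|\tilde H\|_r\lesssim\|H\|_r$.

Apply stability to an orthonormal basis of $I_{x_0}$. If $E_0$ is small, then on any finite $S\subset E_0$ we obtain sections of $I$, of norm $\lesssim1$, whose jets at each point of $S$ are nearly orthonormal. At $y\in S\cap K$ these jets span $I_y$, because the dimension is constant on $K$. Consequently,
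\begin{equation}\label{lift}
\parbox{0.84\textwidth}{if $y\in S\cap K$, then every $P\in I_y$ is the jet at $y$ of a section $G$ of $I$ on $S$ with $\|G\|_1\lesssim|P|_1$.}
\end{equation}

Use the partition associated with $R=\min(r,d(\cdot,K))$. Put $E_z=E_0\cap B_z$ and $M_z=\|\tilde H|_{E_z}\|_{R(z)}$. If $R(z)=r$, then $M_z\le\|\tilde H\|_r$. Otherwise let $y\in K$ be nearest to $z$. Take a section of $\tilde H$ on a finite subset of $E_z\cup\{y\}$ that contains $y$. Remove its jet at $y$ by \eqref{lift}, and then apply \eqref{cut}. This shows that
\[
M_z\lesssim\|\tilde H|_{E_z\cup\{y\}}\|_1\le\|\tilde H\|_r.
\]
The middle term tends to $0$ as $R(z)\to0$, by compactness and stability at the zero jets over $K$.

On $E_z$ we have $\kappa>\kappa_0$. The inner induction gives sections $F_z$ of $\tilde H$ on $E_z$, linear in $H$, with $\|F_z\|_{R(z)}\lesssim M_z$. The series $F_2=\sum\theta_zF_z$ converges in $C^m_X$, since the supports have bounded overlap and $M_z\to0$. Its jets vanish on $K$, and it is a section of $\tilde H$ on $E_0\setminus K$. So $F_1+F_2$ is a solution on $E_0$ at scale $r$, with a universal constant. Lemma \ref{loc} completes the induction.
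\end{proof}

\section{Proofs of the Main Theorems}\label{s8}

\begin{proof}[Proof of Theorem \ref{t4}]
Let $H$ be a bundle of cosets of submodules with $H'=H$, and let $G$ and $V$ be as in \eqref{gl}. On any finite subset of $E\cap V$, Proposition \ref{fin} applied to $H-JG$ gives a section of $H$ within $C\e$ of $G$. So $H$ is stable, and likewise $I$ is stable. The same proposition gives $\|H\|_1\lesssim\|H\|_{[k]}$. Now apply Proposition \ref{sec}.
\end{proof}

The next lemma and its proof follow \cite{G,BMP,F3}.

\begin{lem}\label{stab}
Let $X$ be equiregular and $L\ge2D+1$. Suppose that $H^L(f)$ has nonempty fibers. Then they are cosets of the submodules $H^L_x(0)$, and both $H^L(f)$ and $H^L(0)$ equal their own refinements.
\end{lem}

\begin{proof}
The first assertion follows by induction, by adding and subtracting sections in \eqref{gl} and multiplying them by smooth functions.

Write $H^l$ for either sequence. Taking $|S|=1$ in \eqref{gl} shows that $\dim H^l_y\ge\dim H^{l+1}_x$ for $y$ near $x$. We claim, for $0\le l\le D$, that if $\dim H_x^{2l+1}\ge D-l$, then the fiber at $x$ never changes after step $2l+1$. For $l=0$, the fibers of $H^0$ near $x$ would be all of $\PP$, and the claim is clear.

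Assume the claim for $l$, and let $\dim H_x^{2l+3}\ge D-l-1$. We may suppose that $\dim H_x^{2l+1}=D-l-1$. For $y$ near $x$ we have $\dim H_y^{2l+2}\ge D-l-1$. So $H_y^{2l+2}=H_y^{2l+1}$, either by the claim for $l$ or because the dimensions agree. Refinement is local, so these fibers never change again. The case $l=D$ gives the lemma.
\end{proof}

We now let $X$ be any H\"ormander system. The lifting theorem of Rothschild and Stein \cite{RS} gives the following. Each point has a neighborhood $U$ for which there are a ball $U'\subset\R^{n'}$ and smooth fields
\[
\tilde X_j=X_j+\sum_la_{jl}(x,\tau)\,\partial_{\tau_l}\quad\text{on }U\times U'
\]
that are free up to a step at which their commutators span. In particular, $\tilde X$ is equiregular.

Cover $\Omega_0$ by finitely many such sets $U$. Choose nonnegative $\chi_U\in C_c^\infty(U)$ with sum $1$ on $\Omega_0$. For each $U$, choose a nonnegative $\zeta\in C_c^\infty(U')$ of integral $1$, and define
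\[
\mathcal A_U\tilde F(x)=\chi_U(x)\int\tilde F(x,\tau)\,\zeta(\tau)\,d\tau.
\]
For $h\in C_c^\infty(U\times U')$, integration by parts gives, in the sense of distributions,
\[
X_j\int\tilde Fh\,d\tau=\int(\tilde X_j\tilde F)h\,d\tau+\int\tilde F\Big(X_jh+\sum_l\partial_{\tau_l}(a_{jl}h)\Big)d\tau.
\]
So $\mathcal A_U$ is bounded from $C^m_{\tilde X}(U\times U')$ to $C^m_X(\Omega)$. In the other direction, regarding a function of $x$ as a function of $(x,\tau)$ preserves its jets and does not increase its norm. Take $k$ and $L$ large enough for all of the finitely many lifted systems.

\begin{proof}[Proofs of Theorems \ref{t1} and \ref{t2}]
An extension of $f$ is a section of every $H^l(f)$. This gives necessity and the first inequality in Theorem \ref{t2}.

Conversely, suppose that $H^L(f)$ has nonempty fibers. For each $U$, put
\[
\tilde E=(E\cap\operatorname{supp}\chi_U)\times\operatorname{supp}\zeta,\qquad\tilde f(x,\tau)=f(x).
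\]
Lifting the functions in \eqref{gl} shows, by induction on $l$, that $H^l_x(f)\subset H^l_{(x,\tau)}(\tilde f)$. So $H^L(\tilde f)$ has nonempty fibers, and $\|H^L(\tilde f)\|_{[k]}\le\|H^L(f)\|_{[k]}$. By Lemma \ref{stab} and Theorem \ref{t4}, it has a section $\tilde F_U$ with $\|\tilde F_U\|\lesssim\|H^L(f)\|_{[k]}$. Then
\[
Tf=\sum_U\mathcal A_U\tilde F_U
\]
equals $f$ on $E$ and satisfies the same bound. This proves Theorem \ref{t2}.

If $G$ is any extension of $f$, then $H^L(\tilde f)=JG+H^L(0)$. Thus $H^L(\tilde f)$ depends linearly on $f\in C^m_X(E)$, and so does $Tf$. This proves Theorem \ref{t1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
Let $M$ be the maximum on the right side of the theorem, and let $\eta>0$. The unit ball of $C^m_{\tilde X}$ is equicontinuous on compact sets. So for each $U$ there is a finitely supported probability measure $\zeta'$ on $\operatorname{supp}\zeta$ such that
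\[
\Big|\int\tilde F(x,\tau)\,\zeta(\tau)\,d\tau-\int\tilde F(x,\tau)\,d\zeta'(\tau)\Big|\le\eta\|\tilde F\|\qquad(x\in\operatorname{supp}\chi_U).
\]
Apply Proposition \ref{fin} on $(E\cap\operatorname{supp}\chi_U)\times\operatorname{supp}\zeta'$, with the constant jets $f(x)$ and the seminorms $\mu(x)|P(0)|$. Call the result $\tilde F_U$, and put
\[
F=\sum_U\mathcal A_U\tilde F_U,\qquad v(x)=\sum_U\chi_U(x)\int\tilde F_U(x,\tau)\,d\zeta'(\tau).
\]
Both are linear in $f$, and $\|F\|\lesssim M$. On $E$ we have $\mu|v-f|\lesssim M$ and $|v-F|\lesssim\eta M$.

Fix $b_x\in C_c^\infty(\Omega)$ with $b_x(x)=1$ and $b_x=0$ on the rest of $E$. Choose $\eta$ so that $\eta\sum_{x\in E}\|b_x\|\le1$. Then $Tf=F+\sum_{x\in E}(v(x)-F(x))\,b_x$ has the required properties.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BMP} E. Bierstone, P. Milman and W. Paw\l ucki, \emph{Differentiable functions defined in closed sets. A problem of Whitney}, Invent. Math. \textbf{151} (2003), 329--352.

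\bibitem{BS} Y. Brudnyi and P. Shvartsman, \emph{The Whitney problem of existence of a linear extension operator}, J. Geom. Anal. \textbf{7} (1997), 515--574.

\bibitem{DM} M. Di Marco, \emph{Whitney extension theorem and intrinsic rectifiability of jump sets in Carnot--Carath\'eodory spaces}, arXiv:2609.10471.

\bibitem{D} M. K. Drake, \emph{Approximate extension in Sobolev space}, arXiv:2011.10855.

\bibitem{DIZ} M. Drake, A. Israel and S. Zimmerman, \emph{The Whitney extension problem in Carnot groups}, arXiv:2611.10216.

\bibitem{F1} C. Fefferman, \emph{A sharp form of Whitney's extension theorem}, Ann. of Math. \textbf{161} (2005), 509--577.

\bibitem{F2} C. Fefferman, \emph{Interpolation and extrapolation of smooth functions by linear operators}, Rev. Mat. Iberoam. \textbf{21} (2005), 313--348.

\bibitem{F3} C. Fefferman, \emph{Whitney's extension problem for $C^m$}, Ann. of Math. \textbf{164} (2006), 313--359.

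\bibitem{F4} C. Fefferman, \emph{$C^m$ extension by linear operators}, Ann. of Math. \textbf{166} (2007), 779--835.

\bibitem{FIL} C. Fefferman, A. Israel and G. K. Luli, \emph{Sobolev extension by linear operators}, J. Amer. Math. Soc. \textbf{27} (2014), 69--145.

\bibitem{FL} C. Fefferman and G. K. Luli, \emph{The Brenner--Hochster--Koll\'ar and Whitney problems for vector-valued functions and jets}, Rev. Mat. Iberoam. \textbf{30} (2014), 875--892.

\bibitem{FSS} B. Franchi, R. Serapioni and F. Serra Cassano, \emph{Rectifiability and perimeter in the Heisenberg group}, Math. Ann. \textbf{321} (2001), 479--531.

\bibitem{G} G. Glaeser, \emph{\'Etude de quelques alg\`ebres tayloriennes}, J. Analyse Math. \textbf{6} (1958), 1--124.

\bibitem{NS} A. Nagel and E. M. Stein, \emph{Differentiable control metrics and scaled bump functions}, J. Differential Geom. \textbf{57} (2001), 465--492.

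\bibitem{NSW} A. Nagel, E. M. Stein and S. Wainger, \emph{Balls and metrics defined by vector fields I: Basic properties}, Acta Math. \textbf{155} (1985), 103--147.

\bibitem{RS} L. P. Rothschild and E. M. Stein, \emph{Hypoelliptic differential operators and nilpotent groups}, Acta Math. \textbf{137} (1976), 247--320.

\bibitem{VP} S. K. Vodop'yanov and I. M. Pupyshev, \emph{Whitney-type theorems on extension of functions on Carnot groups}, Siberian Math. J. \textbf{47} (2006), 601--620.

\bibitem{W1} H. Whitney, \emph{Analytic extensions of differentiable functions defined in closed sets}, Trans. Amer. Math. Soc. \textbf{36} (1934), 63--89.

\bibitem{W2} H. Whitney, \emph{Differentiable functions defined in closed sets I}, Trans. Amer. Math. Soc. \textbf{36} (1934), 369--387.

\end{thebibliography}

\end{document}
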